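\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ass}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\U}{\mathcal U}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ulim}[1]{\lim_{#1,\U}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\rb}{\overline\rho}
\newcommand{\db}{\overline\delta}
\newcommand{\dm}{\widehat\delta}

\begin{document}

\title[Asymptotic moduli of UMD spaces]{Asymptotic moduli of UMD spaces and nonlinear applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
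We prove that the moduli of asymptotic uniform smoothness and convexity which a UMD Banach space can attain under renorming are determined by its finite weakly null arrays. We deduce that these moduli are preserved without loss by coarse Lipschitz embeddings, and hence by uniform homeomorphisms, of UMD spaces. An example of Kalton shows that this fails for general Banach spaces. In particular, a separable UMD space which coarse Lipschitz embeds into an $\ell_p$-sum of finite-dimensional spaces, $1<p<\infty$, embeds linearly into such a sum.
\end{abstract}

\maketitle

\section{Introduction}

\noindent The aim of this article is to characterize the asymptotic moduli that a Banach space with unconditional martingale differences (in short, a UMD space) can attain under renorming, and to deduce that these moduli are metric invariants of such spaces.

By a theorem of Ribe, a coarse Lipschitz embedding of one Banach space into another preserves the finite-dimensional subspaces up to a uniform distortion, see e.g.~\cite{glz}. This does not determine Milman's moduli of asymptotic uniform smoothness $\rb$ and convexity $\db$, which describe the finite-codimensional subspaces. For instance, both moduli of an $\ell_p$-sum of finite-dimensional spaces are of order $t^p$, whatever the summands are. A basic problem of the nonlinear theory is to decide when $\rb$ and $\db$ are preserved, up to renorming and constant factors.

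Godefroy, Kalton and Lancien~\cite{gkl} proved that if $\rb_X(t)\le Ct^p$ and $Y$ is uniformly homeomorphic to $X$, then for every $\eps>0$ the space $Y$ has an equivalent norm with $\rb(t)\le C_\eps t^{p-\eps}$. Kalton~\cite{kex} showed that in general $\eps$ cannot be removed. Causey, Fovelle and Lancien~\cite{cfl} proved that upper $\ell_p$ estimates on weakly null trees of finite height do survive, whereas an exact renorming requires trees of infinite height~\cite{c}. For embeddings, Kalton and Randrianarivony~\cite{kr} and Kalton~\cite{kas} obtained upper and lower estimates on spreading models. Exact conclusions were reached in~\cite{kas} for subspaces and quotients of $\ell_p$ and, under restrictions on the exponents, for certain other $\ell_p$-sums; see also Chapter~12 of~\cite{bl}. To our knowledge, the problem has remained open for UMD spaces. This class contains the reflexive Lebesgue, Orlicz, Sobolev and noncommutative $L_p$ spaces, together with their subspaces and quotients.

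Our first result, Theorem~\ref{th:linear}, is linear. It says that a UMD space can be renormed with a prescribed asymptotic modulus if and only if the corresponding estimate holds for the quantities
\[
\lim_{n_1}\cdots\lim_{n_k}\|z^1_{n_1}+\dots+z^k_{n_k}\|,
\]
where $(z^1_n),\dots,(z^k_n)$ are weakly null sequences. Thus no trees, finite or infinite, need to be tested. The proof applies Burkholder's method of extremal functions~\cite{b} to the inequality of McConnell and Hitczenko for tangent martingales. The new step is Lemma~\ref{lem:exchange}, which compensates a weakly null perturbation of one variable of the extremal function by a later copy of the same perturbation in the other variable.

As a nonlinear application, we solve the problem above for UMD spaces and for arbitrary moduli. In Theorem~\ref{th:main} we prove that if a UMD space $Y$ coarse Lipschitz embeds into a reflexive space $X$, then there are a constant $C$ and equivalent norms $|\cdot|_1$, $|\cdot|_2$ on $Y$ such that
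\begin{equation}\label{eq:intro}
\rb_{(Y,|\cdot|_1)}(t)\le\rb_X(Ct),\qquad \db_{(Y,|\cdot|_2)}(t)\ge\db_X(t/C),\qquad t>0.
\end{equation}
The second estimate holds for every Banach space $X$, and even with the larger midpoint modulus of $X$ on the right. In Corollary~\ref{cor:sums} we deduce that, for separable UMD spaces, coarse Lipschitz and linear embeddability into $\ell_p$-sums of finite-dimensional spaces are equivalent.

The metric estimates that we need are adaptations of the arguments of~\cite{kr} and~\cite{kas}. The plan of first estimating arrays and then invoking a linear theorem was used for asymptotic-$c_0$ spaces in~\cite{blms}, where the linear theorem is that of~\cite{fosz}. The $\ell_p$ analogue of the latter is false for general reflexive spaces~\cite{agmm}.

Section~\ref{sec:linear} contains the definitions and the renorming theorem, and ends with the case of power type moduli. Section~\ref{sec:nonlinear} treats coarse Lipschitz embeddings, with $\ell_p$-sums discussed in Section~\ref{sec:sums}. Proofs of some standard facts are collected in Appendix~\ref{sec:tech}.

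\section{Asymptotic moduli under the UMD condition}\label{sec:linear}

\noindent All Banach spaces are real and, unless stated otherwise, infinite-dimensional. We write $B_X$ and $S_X$ for the closed unit ball and the unit sphere of $X$, and $\cof(X)$ for the set of its closed subspaces of finite codimension. For $t\ge0$ we consider the moduli
\begin{align*}
\rb_X(t)&=\sup_{x\in S_X}\ \inf_{E\in\cof(X)}\ \sup_{z\in S_E}\ \|x+tz\|-1,\\
\db_X(t)&=\inf_{x\in S_X}\ \sup_{E\in\cof(X)}\ \inf_{z\in S_E}\ \|x+tz\|-1,\\
\dm_X(t)&=\inf_{x\in S_X}\ \sup_{E\in\cof(X)}\ \inf_{z\in S_E}\ \max_\pm\|x\pm tz\|-1.
\end{align*}
The last one is a version of the midpoint modulus of~\cite{dkrrz}, and clearly $\db_X\le\dm_X$.

\begin{definition}
A \emph{gauge} is a $1$-Lipschitz function $\omega:[0,\infty)\to[0,\infty)$ such that $\omega(0)=0$ and $\omega(t)/t$ is nondecreasing.
\end{definition}

A gauge is nondecreasing and satisfies
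\begin{equation}\label{eq:gauge}
\omega(t)\le t,\qquad \omega(at)\le a\,\omega(t)\quad\text{for }0\le a\le1.
\end{equation}
The three moduli are gauges. Indeed, $t\mapsto\|x+tz\|-1$ is convex, $1$-Lipschitz and zero at the origin, and it is nonnegative when $z$ lies in the kernel of a norming functional of $x$.

From now on we fix a Banach space $Y$ and a free ultrafilter $\U$ on $\mathbb N$.

\begin{definition}
For a weakly null sequence $\sigma=(z_n)$ in $Y$, set $|\sigma|=\ulim n\|z_n\|$. An \emph{array} is a finite, possibly empty, list $\tau=(\sigma^1,\dots,\sigma^k)$ of weakly null sequences $\sigma^i=(z^i_n)$, called its rows. If $\varphi:Y\to\mathbb R$ is bounded on bounded sets and $\omega$ is a gauge, we put
\[
\varphi(\tau)=\ulim{n_1}\cdots\ulim{n_k}\varphi\big(z^1_{n_1}+\dots+z^k_{n_k}\big),
\qquad
\omega[\tau]=\sum_{i=1}^k\omega(|\sigma^i|).
\]
For the empty array these numbers are $\varphi(0)$ and $0$.
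\end{definition}

This defines in particular $\|\tau\|$ and $\varphi(y+\tau)$ for $y\in Y$. We denote by $(\sigma,\tau)$ the array obtained by placing $\sigma=(z_n)$ in front of the rows of $\tau$, so that $\varphi((\sigma,\tau))=\ulim n\varphi(z_n+\tau)$.

\begin{definition}\label{def:estimates}
Let $\omega$ be a gauge and $A\ge1$. The space $Y$ has \emph{upper $\omega$-estimates} with constant $A$ if
\begin{equation}\label{eq:U}
\|\tau\|\le A\,(1+\omega[\tau])\quad\text{for every array }\tau.
\end{equation}
It has \emph{lower $\omega$-estimates} with constant $A$ if
\begin{equation}\label{eq:L}
\omega[\tau]\le1\quad\text{for every array $\tau$ with }\|\tau\|\le 1/A.
\end{equation}
\end{definition}

\begin{remark}\label{rem:signs}
Continuous convex functions are weakly lower semicontinuous. Applying this to one limit at a time, we see that $\|y+\tau\|\ge\|y\|$ and that deleting rows does not increase $\|\tau\|$. By the triangle inequality, changing the signs of some rows therefore multiplies $\|\tau\|$ by at most $2$.
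\end{remark}

In the rest of this section we work under the following hypothesis, where $\|\cdot\|_2$ denotes the norm of $L^2(Y)$.

\begin{ass}\label{ass:umd}
$Y$ is a UMD space: there is $\beta\ge1$ such that
\[
\Big\|\sum_j\eps_jd_j\Big\|_2\le\beta\,\Big\|\sum_jd_j\Big\|_2
\]
for every finite $Y$-valued martingale difference sequence $(d_j)$ and all signs $\eps_j$.
\end{ass}

UMD spaces are superreflexive, see Section~4.3 of~\cite{hnvw}. Hence $Y$ is reflexive and, by the theorems of Enflo and Kakutani, it has the Banach--Saks property. In particular, every weakly null sequence in $Y$ has a subsequence whose Ces\`aro means tend to zero in norm.

\subsection{Existence of the renormings}

Let $(d_j)_{j\le N}$ and $(e_j)_{j\le N}$ be adapted $Y$-valued sequences on a finite probability space with a filtration $(\F_j)_{0\le j\le N}$. Suppose that, conditionally on $\F_{j-1}$, the variables $d_j$ and $e_j$ have the same law and mean zero. We then call $(f,g)=(\sum d_j,\sum e_j)$ a \emph{tangent pair}. The following inequality is due to McConnell~\cite{mc} and Hitczenko, see Section~4.4 of~\cite{hnvw}. Its proof is recalled in Appendix~\ref{sec:tech}.

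\begin{proposition}\label{prop:tangent}
Every tangent pair $(f,g)$ satisfies $\|f\|_2\le\beta^2\|g\|_2$.
\end{proposition}

Set $K=3\beta^2$ and define, for $x,y\in Y$,
\[
\Phi(x,y)=\sup\big\{\|x+f\|_2^2-K^2\|y+g\|_2^2:\ (f,g)\text{ a tangent pair}\big\}.
\]

\begin{lemma}\label{lem:phi}
The function $\Phi$ is Lipschitz on bounded sets, $\Phi(-x,-y)=\Phi(x,y)$, and
\begin{equation}\label{eq:phibounds}
\|x\|^2-K^2\|y\|^2\le\Phi(x,y)\le2\|x\|^2-\|y\|^2.
\end{equation}
If $d$ and $e$ are finitely valued random vectors with the same law and mean zero, then
\begin{equation}\label{eq:concave}
\E\,\Phi(x+d,y+e)\le\Phi(x,y).
\end{equation}
\end{lemma}

\begin{proof}
The symmetry is clear, and the pair $(0,0)$ gives the lower bound. For a tangent pair $(f,g)$ put $u=\|y+g\|_2$. By Jensen's inequality $u\ge\|y\|$. Hence $\|g\|_2\le2u$ and, by Proposition~\ref{prop:tangent}, $\|f\|_2\le2\beta^2u$. It follows that
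\begin{equation}\label{eq:coercive}
\|x+f\|_2^2-K^2u^2\le2\|x\|^2+8\beta^4u^2-9\beta^4u^2\le2\|x\|^2-u^2,
\end{equation}
which gives the upper bound.

Let $\|x\|,\|y\|\le R$. By \eqref{eq:coercive}, a pair which does at least as well as $(0,0)$ has $u^2\le(2+K^2)R^2$. So the supremum may be restricted to the pairs with $\|f\|_2,\|g\|_2\le2\beta^2(2+K^2)^{1/2}R$. On this set of $(x,y)$, the function $\Phi$ is therefore a supremum of uniformly Lipschitz functions.

To prove \eqref{eq:concave}, choose for each value of $(d,e)$ a tangent pair which attains $\Phi(x+d,y+e)$ up to $\eps$. By adding zero differences we may assume that all these pairs have the same length. Take $(d,e)$ as a first step and continue with the chosen pair. The result is a tangent pair, so $\Phi(x,y)\ge\E\,\Phi(x+d,y+e)-\eps$.
\end{proof}

The next lemma connects $\Phi$ with the weak topology.

\begin{lemma}\label{lem:exchange}
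For every $x\in Y$, every array $\tau$ and every weakly null sequence $\sigma=(z_m)$,
\begin{align}
\ulim m\Phi\big(x+z_m,(\sigma,\tau)\big)&\le\Phi(x,\tau),\label{eq:ex1}\\
\ulim m\Phi\big((\sigma,\tau),x+z_m\big)&\le\Phi(\tau,x).\label{eq:ex2}
\end{align}
\end{lemma}

\begin{proof}
Put $\Psi(u,v)=\Phi(x+u,v+\tau)$ in the first case and $\Psi(u,v)=\Phi(v+\tau,x+u)$ in the second. Limits along $\U$ preserve Lipschitz bounds and commute with finite averages. Hence $\Psi$ is Lipschitz on bounded sets and, by \eqref{eq:concave},
\begin{equation}\label{eq:psi}
\E\,\Psi(d,e)\le\Psi(0,0)
\end{equation}
whenever $d$ and $e$ are finitely valued, with the same law and mean zero. In both cases we must show that
\[
L:=\ulim m\ulim n\Psi(z_m,z_n)\le\Psi(0,0).
\]

Fix $\eps>0$. Choosing indices one after the other in suitable members of $\U$, we find a subsequence $(w_j)$ of $(z_m)$ with
\[
\Psi(w_i,w_j)>L-\eps\quad\text{for all }i<j.
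\]
This property passes to subsequences. By the Banach--Saks property we may thus assume that $\bar w_N=N^{-1}\sum_{j\le N}w_j$ tends to zero in norm.

Let $J$ be uniformly distributed on $\{1,\dots,N\}$. Set $J'=J+1$ if $J<N$, and $J'=1$ if $J=N$. The vectors $d=w_J-\bar w_N$ and $e=w_{J'}-\bar w_N$ have the same law and mean zero. By \eqref{eq:psi} and the Lipschitz property,
\[
\Psi(0,0)\ge\frac{N-1}{N}(L-\eps)+\frac1N\Psi(w_N,w_1)-c\,\|\bar w_N\|,
\]
with $c$ independent of $N$. Let $N\to\infty$ and then $\eps\to0$.
\end{proof}

Below, an inequality for limits along $\U$ which holds for all weakly null sequences will be used for upper or lower limits as well. To justify this, it suffices to pass to a subsequence along which the upper or lower limit is attained.

\begin{proposition}\label{prop:smooth}
If $Y$ has upper $\omega$-estimates with constant $A$, then it has an equivalent norm with $\rb(t)\le\omega(Ct)$ for all $t>0$, where $C$ depends only on $A$ and $\beta$.
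\end{proposition}

\begin{proof}
\textbf{Step 1.} Put $M=K^2A^2+1$ and
\[
V(x,\tau)=\Phi(x,\tau)+M(1+\omega[\tau])^2.
\]
By \eqref{eq:phibounds} and \eqref{eq:U},
\begin{equation}\label{eq:V}
V(x,\tau)\ge\|x\|^2+(1+\omega[\tau])^2.
\end{equation}
Define $G(x)=\inf_\tau V(x,\tau)^{1/2}$, the infimum being over all arrays. This function is even. From \eqref{eq:V} and the empty array we get
\begin{equation}\label{eq:Gbounds}
\|x\|\le G(x)\le2\|x\|+M.
\end{equation}
Let $\sigma=(z_m)$ be weakly null and $a=\omega(|\sigma|)$. For every $\tau$, \eqref{eq:ex1} and \eqref{eq:V} give
\begin{align*}
\ulim m G(x+z_m)^2&\le\ulim m V\big(x+z_m,(\sigma,\tau)\big)\\
&\le V(x,\tau)+2M(1+\omega[\tau])a+Ma^2\le\big(V(x,\tau)^{1/2}+Ma\big)^2.
\end{align*}
Taking the infimum over $\tau$, we conclude that
\begin{equation}\label{eq:Gstep}
\limsup_m G(x+z_m)\le G(x)+M\omega(t)
\end{equation}
whenever $(z_m)$ is weakly null and $\|z_m\|\le t$.

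\textbf{Step 2.} Let $\widetilde G(x)$ be the infimum of $\sum\lambda_iG(x_i)$ over all finite convex combinations $x=\sum\lambda_ix_i$. This function is even and convex and satisfies \eqref{eq:Gbounds}, so it is continuous. It also satisfies \eqref{eq:Gstep}, because $\widetilde G(x+z_m)\le\sum\lambda_iG(x_i+z_m)$.

The set $\{\widetilde G\le2M\}$ lies between $\frac M2B_Y$ and $2MB_Y$. It is the unit ball of an equivalent norm $|\cdot|$, and $\widetilde G=2M$ on the unit sphere of this norm. Since $\widetilde G(0)\le M$, convexity along rays yields
\[
\widetilde G(y)\ge2M+M(|y|-1)\quad\text{if }|y|\ge1.
\]
Now let $|x|=1$ and let $(z_m)$ be weakly null with $|z_m|=t$. Then $\|z_m\|\le2Mt$, so \eqref{eq:Gstep} for $\widetilde G$ gives $\limsup_m|x+z_m|\le1+\omega(2Mt)$. By Lemma~\ref{lem:seq}(ii), the claim holds with $C=2M$.
\end{proof}

\begin{proposition}\label{prop:convex}
If $Y$ has lower $\omega$-estimates with constant $A$, then it has an equivalent norm with $\db(t)\ge\omega(t/C)$ for all $t>0$, where $C$ depends only on $A$ and $\beta$.
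\end{proposition}

\begin{proof}
\textbf{Step 1.} Put $r=1/(3KA)$ and $\lambda=K^2r^2=1/(9A^2)$, and define
\[
W(x,\tau)=\lambda\min\{\omega[\tau],1\}-\Phi(\tau,x),\qquad H(x)=\sup_\tau W(x,\tau).
\]
The function $H$ is even. By \eqref{eq:phibounds}, $W(x,\tau)\ge0$ for the empty array, and for every array
\[
W(x,\tau)\le\lambda+K^2\|x\|^2-\|\tau\|^2.
\]
Let $\|x\|\le r$. Then $0\le H(x)\le2\lambda$, and in the definition of $H(x)$ we need only consider arrays with $\|\tau\|^2\le2\lambda$. Such arrays satisfy $\|2\tau\|\le1/A$. Hence $\omega[\tau]\le\frac12\omega[2\tau]\le\frac12$ by \eqref{eq:gauge} and \eqref{eq:L}.

If $\sigma=(z_m)$ is weakly null and $|\sigma|\le2r$, then also $\omega(|\sigma|)\le2r\le\frac12$. Thus $\omega[(\sigma,\tau)]\le1$, and \eqref{eq:ex2} gives
\[
\ulim m H(x+z_m)\ge\ulim m W\big(x+z_m,(\sigma,\tau)\big)\ge W(x,\tau)+\lambda\omega(|\sigma|).
\]
We conclude that
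\begin{equation}\label{eq:Hstep}
\liminf_mH(x+z_m)\ge H(x)+\lambda\omega(u)
\end{equation}
whenever $\|x\|\le r$, $(z_m)$ is weakly null and $\|z_m\|\to u\le2r$.

\textbf{Step 2.} We convexify $H$ by duality. Set
\[
H^*(x^*)=\sup_{\|x\|\le r}\big(\langle x^*,x\rangle-H(x)\big),\qquad
h(x)=\sup_{x^*\in Y^*}\big(\langle x^*,x\rangle-H^*(x^*)\big).
\]
Then $h:Y\to[0,\infty]$ is even and convex, and $h\le H\le2\lambda$ on $rB_Y$. We claim that
\begin{equation}\label{eq:hstep}
\liminf_m h(x+z_m)\ge h(x)+\lambda\omega(t/4)
\end{equation}
whenever $\|x\|\le r$, $(z_m)$ is weakly null and $\|z_m\|\to t>0$.

We may assume that $h(x+z_m)$ converges in $[0,\infty]$, and then pass freely to subsequences. Put $s=4\lambda\omega(t/4)/t$. Take norming functionals $y_m^*\in S_{Y^*}$ for $z_m$. By reflexivity we may assume that they converge weakly to some $y^*$. The functionals $z_m^*=\frac s2(y^*_m-y^*)$ are weakly null, and
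\[
\|z^*_m\|\le s,\qquad\langle z_m^*,z_m\rangle\to st/2.
\]
Fix $x^*\in Y^*$ and choose $x_m\in rB_Y$ attaining $H^*(x^*+z_m^*)$ up to $1/m$. Along a subsequence, $x_m=x'+w_m$, where $\|x'\|\le r$, $(w_m)$ is weakly null and $\|w_m\|\to u\le2r$. By \eqref{eq:Hstep},
\[
\limsup_mH^*(x^*+z_m^*)\le\langle x^*,x'\rangle-H(x')+su-\lambda\omega(u)\le H^*(x^*)+st/4.
\]
The last inequality is clear if $u\le t/4$, while for $u>t/4$ we have $\lambda\omega(u)\ge su$. Therefore
\begin{align*}
\lim_mh(x+z_m)&\ge\liminf_m\big(\langle x^*+z^*_m,x+z_m\rangle-H^*(x^*+z_m^*)\big)\\
&\ge\langle x^*,x\rangle-H^*(x^*)+st/4.
\end{align*}
Taking the supremum over $x^*$ proves \eqref{eq:hstep}.

\textbf{Step 3.} Let $q(x)=h(x)+8\lambda\|x\|/r$. This function satisfies \eqref{eq:hstep} too, since the norm is weakly lower semicontinuous. It is convex and at most $10\lambda$ on $rB_Y$, hence continuous in the interior of that ball. The set $\{q\le4\lambda\}$ lies between $\frac r4B_Y$ and $\frac r2B_Y$. It is the unit ball of an equivalent norm $|\cdot|$. We have $q(y)=4\lambda$ if $|y|=1$, and $q(y)\le10\lambda$ if $|y|=2$. By convexity,
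\[
q(y)\le4\lambda+6\lambda(|y|-1)^+\quad\text{if }|y|\le2.
\]
Let $|x|=1$ and let $(z_m)$ be weakly null with $|z_m|=t\in(0,1]$. Then $\|z_m\|\ge rt/4$ and $\liminf_m|x+z_m|\ge1$. Thus \eqref{eq:hstep} for $q$ gives
\[
\liminf_m|x+z_m|\ge1+\tfrac16\omega(rt/16)\ge1+\omega(rt/96).
\]
By Lemma~\ref{lem:seq}(ii), $\db(t)\ge\omega(rt/96)$ for $t\le1$. Finally, $\db(t)\ge\db(t/4)$ for $t\le4$, and $\db(t)\ge t-2\ge t/2$ for $t\ge4$. So the claim holds with $C=384/r$.
\end{proof}

\begin{theorem}\label{th:linear}
Let $Y$ be a UMD space and let $\omega$ be a gauge.
\begin{enumerate}
\item[(a)] $Y$ has an equivalent norm with $\rb(t)\le\omega(Ct)$ for some $C\ge1$ and all $t>0$ if and only if it has upper $\omega$-estimates.
\item[(b)] $Y$ has an equivalent norm with $\db(t)\ge\omega(t/C)$ for some $C\ge1$ and all $t>0$ if and only if it has lower $\omega$-estimates.
\end{enumerate}
\end{theorem}

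\begin{proof}
The estimates are sufficient by Propositions~\ref{prop:smooth} and~\ref{prop:convex}. For the converse, let $X$ be the space $Y$ with the new norm. We apply Propositions~\ref{prop:upper} and~\ref{prop:lower} below, whose proofs do not use the present theorem, to a multiple of the identity. They show that $Y$ has upper $\rb_X$-estimates and lower $\dm_X$-estimates, with some constant $A$. In case (a) we have $\rb_X[\tau/C]\le\omega[\tau]$, and in case (b) we have $\omega[\tau]\le\dm_X[C\tau]$. This gives the required $\omega$-estimates with constant $CA$.
\end{proof}

\subsection{The case of power type}

Let $1<p<\infty$. A norm is called $p$-AUS if $\rb(t)\le Ct^p$, and $p$-AUC if $\db(t)\ge t^p/C$, for some $C$ and all $t\in(0,1]$. For an array $\tau=(\sigma^1,\dots,\sigma^k)$ write $|\tau|_p=(\sum_i|\sigma^i|^p)^{1/p}$.

\begin{proposition}\label{prop:power}
Let $Y$ be a UMD space. Then $Y$ has an equivalent $p$-AUS norm if and only if $\|\tau\|\le C|\tau|_p$ for some $C$ and all arrays $\tau$. It has an equivalent $p$-AUC norm if and only if $|\tau|_p\le C\|\tau\|$ for some $C$ and all arrays $\tau$.
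\end{proposition}

\begin{proof}
Consider the gauge $\omega(t)=\int_0^t\min\{s^{p-1},1\}\,ds$. It lies between $\frac1p\min\{t,t^p\}$ and $\min\{t,t^p\}$. Hence, by \eqref{eq:gauge}, the norms in Theorem~\ref{th:linear} are exactly the $p$-AUS and the $p$-AUC norms, respectively.

If $|\tau|_p\le1$, then $\omega[\tau]\le1$. Moreover $|\tau|_p\le1+p\,\omega[\tau]$ for every $\tau$, as one sees by treating the rows with $|\sigma^i|\le1$ and those with $|\sigma^i|>1$ separately. By homogeneity, \eqref{eq:U} and \eqref{eq:L} are therefore equivalent to the two stated inequalities.
\end{proof}

\begin{remark}
An array is a special weakly null tree of finite height. Hence the class $\mathsf A_p$ of~\cite{cfl}, defined by upper $\ell_p$ estimates on such trees, contains the same UMD spaces as the class $\mathsf T_p$ of spaces with an equivalent $p$-AUS norm.
\end{remark}

\section{Coarse Lipschitz embeddings of UMD spaces}\label{sec:nonlinear}

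\noindent Let $X$ and $Y$ be Banach spaces. We say that $Y$ \emph{coarse Lipschitz embeds} into $X$ with distortion $D\ge1$ if there are a map $F:Y\to X$ and a number $b\ge0$ such that
\begin{equation}\label{eq:cl}
\|y-y'\|-b\le\|F(y)-F(y')\|\le D\|y-y'\|+b,\qquad y,y'\in Y.
\end{equation}
Every uniform homeomorphism between Banach spaces has a scalar multiple of this form, see~\cite{glz}. Replacing $F$ by $y\mapsto\eps F(y/\eps)$, we can make $b$ arbitrarily small without changing $D$.

The next two propositions do not need Assumption~\ref{ass:umd}. The first is the concentration argument of~\cite{kr}, written for arrays.

\begin{proposition}\label{prop:upper}
If $Y$ coarse Lipschitz embeds into a reflexive space $X$ with distortion $D$, then $Y$ has upper $\rb_X$-estimates with constant $4D$.
\end{proposition}

\begin{proof}
Let $\tau$ have rows $\sigma^j=(z^j_n)$, $1\le j\le k$. Put $u_k(n_1,\dots,n_k)=F(\sum_jz^j_{n_j})$. For $j=k,\dots,1$, let $u_{j-1}(n_1,\dots,n_{j-1})$ be the weak limit of $u_j(n_1,\dots,n_j)$ as $n_j$ runs along $\U$. These limits exist by reflexivity, and $u_0$ is a point of $X$.

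By \eqref{eq:cl} and weak lower semicontinuity, replacing $n_j=n$ by $n_j=n'$ changes $u_j$ by at most $D\|z^j_n-z^j_{n'}\|+b$. So $u_j-u_{j-1}$ is weakly null along $\U$ in the index $n_j$, and
\[
\ulim{n_j}\|u_j-u_{j-1}\|\le t_j:=2D|\sigma^j|+b.
\]
Set $s_j=\max\{1,\|u_j-u_0\|\}$. Lemma~\ref{lem:seq}(i) and \eqref{eq:gauge} give
\[
\ulim{n_j}s_j\le s_{j-1}+s_{j-1}\rb_X(t_j/s_{j-1})\le s_{j-1}+\rb_X(t_j).
\]
Hence the function $\varphi(y)=\|F(y)-u_0\|$ satisfies $\varphi(\tau)\le1+\sum_j\rb_X(t_j)$.

By \eqref{eq:cl}, $\|y-y'\|\le b+\varphi(y)+\varphi(y')$. We take the iterated limit along $\tau$ first in $y'$, using Remark~\ref{rem:signs}, and then in $y$. This yields $\|\tau\|\le b+2\varphi(\tau)$. Letting $b\to0$, we obtain $\|\tau\|\le2(1+\rb_X[2D\tau])$. It remains to replace $\tau$ by $\tau/(2D)$.
\end{proof}

The second proposition rests on Enflo's method of approximate midpoints, iterated over several scales in the spirit of~\cite{kas}.

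\begin{proposition}\label{prop:lower}
If $Y$ coarse Lipschitz embeds into a Banach space $X$ with distortion $D$, then $Y$ has lower $\dm_X$-estimates with constant $5D$.
\end{proposition}

\begin{proof}
For $s\ge1$ and $y\in Y$ define
\[
\nu_s(y)=\frac1s\sup_{v\in Y}\|F(v+sy)-F(v)\|\le D\|y\|+b.
\]

\textbf{Step 1.} Let $\sigma=(z_n)$ be weakly null and $a=\dm_X\big((|\sigma|-b)^+/2\big)$. We show that
\begin{equation}\label{eq:mid}
R:=\ulim n\max_\pm\nu_s(y\pm z_n)\ge\min\{\nu_{2s}(y)+a,1\}.
\end{equation}
Fix $v\in Y$ and put
\[
x=\frac{F(v+2sy)-F(v)}{2s},\qquad w_n=\frac{F(v+sy+sz_n)-F(v)}{s}-x.
\]
Then $\|x\pm w_n\|\le\nu_s(y\pm z_n)$, and in particular $R\ge\|x\|$. The supremum of $\|x\|$ over $v$ is $\nu_{2s}(y)$. So it suffices to prove that $R\ge\|x\|+a$ when $\|x\|\le1$ and $|\sigma|>b$.

Take $R'>R$ and $0<\eta<|\sigma|-b$. The set
\[
\mathcal C=\{w\in X:\ \|x+w\|\le R',\ \|x-w\|\le R'\}
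\]
is bounded, convex and symmetric. Since $(z_n)$ is weakly null, there is an infinite set of indices on which $w_n\in\mathcal C$ and $\|z_m-z_n\|>\eta+b$ for $m\ne n$. On this set $\|w_m-w_n\|>\eta$ by \eqref{eq:cl}, and $(w_m-w_n)/2\in\mathcal C$.

Let $E\in\cof(X)$. Bounded subsets of $X/E$ are totally bounded, so some of these differences are arbitrarily close to $E$. Scaling them down, we find in $\mathcal C$ vectors of norm $\eta/2$ arbitrarily close to $E$. Hence
\[
\inf_{z\in S_E}\max_\pm\big\|x\pm\tfrac\eta2z\big\|\le R'\quad\text{for every }E\in\cof(X).
\]
If $x\ne0$, this and \eqref{eq:gauge} give
\[
R'\ge\|x\|+\|x\|\,\dm_X\Big(\frac{\eta}{2\|x\|}\Big)\ge\|x\|+\dm_X(\eta/2).
\]
If $x=0$, then $R'\ge\eta/2\ge\dm_X(\eta/2)$. Letting $R'\downarrow R$ and $\eta\uparrow|\sigma|-b$ proves \eqref{eq:mid}.

\textbf{Step 2.} Let $\tau$ have rows $\sigma^j=(z^j_n)$, $1\le j\le k$. Put $a_j=\dm_X\big((|\sigma^j|-b)^+/2\big)$, $N_0=0$ and
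\[
N_j=\ulim{n_1}\cdots\ulim{n_j}\ \max_{\eps\in\{-1,1\}^j}\nu_{2^{k-j}}\Big(\sum_{i\le j}\eps_iz^i_{n_i}\Big).
\]
Applying \eqref{eq:mid} to the innermost limit, we get $N_j\ge\min\{N_{j-1}+a_j,1\}$. Hence $N_k\ge\min\{\sum_ja_j,1\}$. On the other hand, limits along $\U$ commute with finite maxima, so $N_k\le2D\|\tau\|+b$ by Remark~\ref{rem:signs}. We let $b\to0$ and replace $\tau$ by $2\tau$ to obtain
\[
\min\{\dm_X[\tau],1\}\le4D\|\tau\|.
\]
This implies \eqref{eq:L} with $A=5D$.
\end{proof}

We can now prove the invariance of the asymptotic moduli announced in \eqref{eq:intro}.

\begin{theorem}\label{th:main}
Let $Y$ be a UMD space with constant $\beta$ which coarse Lipschitz embeds into a Banach space $X$ with distortion $D$. There is a constant $C$, depending only on $\beta$ and $D$, with the following properties.
\begin{enumerate}
\item[(a)] If $X$ is reflexive, then $Y$ has an equivalent norm with $\rb(t)\le\rb_X(Ct)$ for all $t>0$.
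\item[(b)] $Y$ has an equivalent norm with $\db(t)\ge\dm_X(t/C)\ge\db_X(t/C)$ for all $t>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (a), combine Propositions~\ref{prop:upper} and~\ref{prop:smooth} with $\omega=\rb_X$. For (b), combine Propositions~\ref{prop:lower} and~\ref{prop:convex} with $\omega=\dm_X$.
\end{proof}

The UMD hypothesis may also be placed on the target.

\begin{corollary}\label{cor:target}
Let $X$ be a UMD space and let $Y$ be any Banach space which coarse Lipschitz embeds into $X$. Then both conclusions of Theorem~\ref{th:main} hold. In particular, if $X$ has an equivalent $p$-AUS (respectively $p$-AUC) norm, then so does $Y$.
\end{corollary}

\begin{proof}
By Ribe's theorem (see Section~3.1 of~\cite{glz}), there is a constant $L$ such that every finite-dimensional subspace of $Y$ is $L$-isomorphic to a subspace of $X$. The UMD inequality need only be checked on finitely valued martingales, so $Y$ is a UMD space. Since $X$ is reflexive, Theorem~\ref{th:main} applies to every equivalent norm on $X$.
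\end{proof}

\begin{remark}
Neither hypothesis in (a) can be dropped. Without the UMD condition, the existence of an equivalent $p$-AUS norm is not preserved even by uniform homeomorphisms~\cite{kex}. As for reflexivity, $\ell_2$ Lipschitz embeds into $c_0$ by Aharoni's theorem. Since $\rb_{c_0}$ vanishes on $[0,1]$, the space $\ell_2$ does not have upper $\rb_{c_0}$-estimates. Note also that the norms in (a) and (b) are constructed separately. We do not claim that one norm satisfies both estimates.
\end{remark}

\begin{remark}
Taking $X=Y$ in (b), we see that a UMD space can be renormed so that its modulus of asymptotic uniform convexity is as good as its midpoint modulus. For general reflexive spaces even the qualitative version of this statement fails~\cite{oai}.
\end{remark}

\subsection{Embeddings into $\ell_p$-sums of finite-dimensional spaces}\label{sec:sums}

Let $1<p<\infty$. We use the following theorem of Johnson, Lindenstrauss, Preiss and Schechtman~\cite{jlps}; see also~\cite{os} and Section~3.1 of~\cite{glz}. A separable reflexive space which has an equivalent $p$-AUS norm and an equivalent $p$-AUC norm is isomorphic to a subspace of an $\ell_p$-sum of finite-dimensional spaces. Here it is essential that neither exponent suffers any loss.

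\begin{corollary}\label{cor:sums}
For a separable UMD space $Y$, the following statements are equivalent:
\begin{enumerate}
\item[(i)] $Y$ coarse Lipschitz embeds into an $\ell_p$-sum of finite-dimensional spaces;
\item[(ii)] there is $C$ such that $C^{-1}|\tau|_p\le\|\tau\|\le C|\tau|_p$ for every array $\tau$ in $Y$;
\item[(iii)] $Y$ is isomorphic to a subspace of an $\ell_p$-sum of finite-dimensional spaces.
\end{enumerate}
\end{corollary}

\begin{proof}
An $\ell_p$-sum $X$ of finite-dimensional spaces is reflexive, and $\rb_X(t)=\db_X(t)=(1+t^p)^{1/p}-1$. Hence (i) implies (ii) by Theorem~\ref{th:main} and Proposition~\ref{prop:power}. The same proposition and the theorem just quoted show that (ii) implies (iii). Clearly (iii) implies (i).
\end{proof}

\begin{remark}
Condition (ii) says that the asymptotic models generated by weakly null arrays are uniformly equivalent to the basis of $\ell_p$. Halbeisen and Odell~\cite{ho} asked whether a space with a unique asymptotic model must contain an asymptotic-$\ell_p$ subspace. The answer is negative in general~\cite{agmm}, whereas a separable UMD space satisfying (ii) embeds as a whole into an $\ell_p$-sum. Superreflexivity is not enough for this: the $p$-convexified Tsirelson space~\cite{fj} is superreflexive and satisfies (ii), but contains no copy of $\ell_p$.
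\end{remark}

\appendix

\section{Technical Results}\label{sec:tech}

\noindent We first record the standard description of the moduli by weakly null sequences.

\begin{lemma}\label{lem:seq}
Let $X$ be a Banach space and $t\ge0$.
\begin{enumerate}
\item[(i)] Let $s>0$ and $\|x\|\le s$. If $(z_n)$ is bounded, tends weakly to zero along $\U$, and $\ulim n\|z_n\|\le t$, then
\[
\ulim n\|x+z_n\|\le s+s\,\rb_X(t/s).
\]
\item[(ii)] Let $X$ be reflexive. If $\limsup_n\|x+tz_n\|\le1+a$ for all $x\in S_X$ and all weakly null sequences $(z_n)$ in $S_X$, then $\rb_X(t)\le a$. If $\liminf_n\|x+tz_n\|\ge1+a$ for all such $x$ and $(z_n)$, then $\db_X(t)\ge a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By convexity in $x$ and homogeneity we may assume that $\|x\|=s=1$. Given $\eps>0$, choose $E\in\cof(X)$ such that $\|x+tz\|\le1+\rb_X(t)+\eps$ for $z\in S_E$. By convexity the same bound holds for $z\in B_E$. Since $X/E$ is finite-dimensional, the distance from $z_n$ to $E$ tends to zero along $\U$. So does the distance from $z_n$ to $tB_E$, and the claim follows.

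(ii) Suppose that $\rb_X(t)>a'>a$. Then for some $x\in S_X$ the set
\[
\{z\in S_X:\ \|x+tz\|>1+a'\}
\]
meets every $E\in\cof(X)$, so it has $0$ in its weak closure. This set is relatively weakly compact. By the Eberlein--\v Smulian theorem it therefore contains a weakly null sequence, which contradicts the hypothesis. If $\db_X(t)<a'<a$, argue in the same way with the set $\{z\in S_X:\|x+tz\|<1+a'\}$.
\end{proof}

\noindent\emph{Proof of Proposition~\ref{prop:tangent}.} We use the decoupling argument found in~\cite{ms}. Enlarge the probability space by variables $c_1,\dots,c_N$ with the following property: conditionally on $\F_N$ they are independent, and $c_j$ is distributed according to the conditional law of $d_j$ given $\F_{j-1}$. Put
\[
\mathcal G_{2j}=\F_j\vee\sigma(c_1,\dots,c_j),\qquad
\mathcal G_{2j-1}=\mathcal G_{2j-2}\vee\sigma(d_j+c_j).
\]
Given $\mathcal G_{2j-2}$, the variables $d_j$ and $c_j$ are independent, identically distributed and centered. Therefore
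\[
\frac{d_1+c_1}2,\ \frac{d_1-c_1}2,\ \dots,\ \frac{d_N+c_N}2,\ \frac{d_N-c_N}2
\]
is a martingale difference sequence for $(\mathcal G_j)$. Its sum is $f$ and its alternating sum is $c=\sum_jc_j$. Assumption~\ref{ass:umd} gives $\|f\|_2\le\beta\|c\|_2$. Since $e_j$ has the same conditional law as $d_j$, the same argument applies to $(e_j)$ and $(c_j)$, and it gives $\|c\|_2\le\beta\|g\|_2$. \qed

\begin{thebibliography}{99}

\bibitem{agmm} S.~A. Argyros, A.~Georgiou, A.~Manoussakis and P.~Motakis, The complete separation of the two finer asymptotic $\ell_p$ structures for $1\le p<\infty$, \emph{Forum Math. Sigma} 10 (2022).

\bibitem{bl} F.~Baudier and G.~Lancien, \emph{Asymptotic and nonlinear geometries of Banach spaces and their interactions}, arXiv:2512.00817.

\bibitem{blms} F.~Baudier, G.~Lancien, P.~Motakis and Th.~Schlumprecht, A new coarsely rigid class of Banach spaces, \emph{J. Inst. Math. Jussieu} 20 (2021).

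\bibitem{b} D.~L. Burkholder, Martingales and Fourier analysis in Banach spaces, in \emph{Probability and Analysis}, Lecture Notes in Math. 1206, Springer, 1986.

\bibitem{c} R.~M. Causey, Power type asymptotically uniformly smooth and asymptotically uniformly flat Banach spaces, \emph{Positivity} 22 (2018).

\bibitem{cfl} R.~M. Causey, A.~Fovelle and G.~Lancien, Asymptotic smoothness in Banach spaces, three-space properties and applications, arXiv:2110.06710.

\bibitem{dkrrz} S.~J. Dilworth, D.~Kutzarova, N.~L. Randrianarivony, J.~P. Revalski and N.~V. Zhivkov, Lenses and asymptotic midpoint uniform convexity, \emph{J. Math. Anal. Appl.} 436 (2016).

\bibitem{fj} T.~Figiel and W.~B. Johnson, A uniformly convex Banach space which contains no $\ell_p$, \emph{Compositio Math.} 29 (1974).

\bibitem{fosz} D.~Freeman, E.~Odell, B.~Sari and B.~Zheng, On spreading sequences and asymptotic structures, \emph{Trans. Amer. Math. Soc.} 370 (2018).

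\bibitem{gkl} G.~Godefroy, N.~J. Kalton and G.~Lancien, Szlenk indices and uniform homeomorphisms, \emph{Trans. Amer. Math. Soc.} 353 (2001).

\bibitem{glz} G.~Godefroy, G.~Lancien and V.~Zizler, The non-linear geometry of Banach spaces after Nigel Kalton, \emph{Rocky Mountain J. Math.} 44 (2014); arXiv:1207.2958.

\bibitem{ho} L.~Halbeisen and E.~Odell, On asymptotic models in Banach spaces, \emph{Israel J. Math.} 139 (2004).

\bibitem{hnvw} T.~Hyt\"onen, J.~van Neerven, M.~Veraar and L.~Weis, \emph{Analysis in Banach Spaces, Volume I}, Springer, 2016.

\bibitem{jlps} W.~B. Johnson, J.~Lindenstrauss, D.~Preiss and G.~Schechtman, Almost Fr\'echet differentiability of Lipschitz mappings between infinite-dimensional Banach spaces, \emph{Proc. London Math. Soc.} 84 (2002).

\bibitem{kex} N.~J. Kalton, Examples of uniformly homeomorphic Banach spaces, \emph{Israel J. Math.} 194 (2013).

\bibitem{kas} N.~J. Kalton, Uniform homeomorphisms of Banach spaces and asymptotic structure, \emph{Trans. Amer. Math. Soc.} 365 (2013).

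\bibitem{kr} N.~J. Kalton and N.~L. Randrianarivony, The coarse Lipschitz geometry of $\ell_p\oplus\ell_q$, \emph{Math. Ann.} 341 (2008).

\bibitem{mc} T.~R. McConnell, Decoupling and stochastic integration in UMD Banach spaces, \emph{Probab. Math. Statist.} 10 (1989).

\bibitem{ms} S.~Montgomery-Smith, Concrete representation of martingales, \emph{Electron. J. Probab.} 3 (1998).

\bibitem{os} E.~Odell and Th.~Schlumprecht, Trees and branches in Banach spaces, \emph{Trans. Amer. Math. Soc.} 354 (2002).

\bibitem{oai} OpenAI, Midpoint convexity from bounded tree potentials and path costs, preprint, 2026, \texttt{github.com/openai/math}.

\end{thebibliography}

\end{document}
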